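\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}

\title{Sharp Gaussian approximation for high-dimensional maxima\\ with arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simultaneous inference often rests on approximating the largest of $p$ sample averages by the largest coordinate of a Gaussian vector. For an unrestricted covariance matrix this has been justified when $(\log p)^5=o(n)$, whereas Chernozhukov, Chetverikov and Kato conjectured that $(\log p)^3=o(n)$ is enough. We prove the conjecture for bounded observations. For sub-exponential observations we show that the necessary and sufficient condition is $(\log p)^3(\log n)^2=o(n)$. The multiplier bootstrap is consistent under the same conditions. We also show that the two expected maxima differ by $O(n^{-1/2}\log p)$ for bounded observations, which is best possible. The proof lets the earlier observations assign selection weights to the coordinates and updates these weights by one step with each new observation. The gain from the update offsets the third-order error in Lindeberg's method.
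\end{abstract}

\section{Introduction}

Many multiple testing procedures compare the largest of $p$ standardized averages with a critical value taken from a Gaussian vector or from a bootstrap. In genomic screening, for example, $p$ far exceeds the sample size $n$ and neighbouring coordinates can be almost collinear. It is therefore important to know how large $p$ may be when nothing is assumed about the correlations.

\citet{CCK13,CCK17} showed that the Gaussian approximation is valid when $(\log p)^7=o(n)$. The second paper conjectured that the right condition for approximation over rectangles is $(\log p)^3=o(n)$; see \citet{DL21} for an account. The exponent was lowered to $5$ by \citet{Koike21} and \citet{CCKK22}, and for the bootstrap by \citet{DZ20}. The exponent $3$ has been reached, up to powers of $\log n$, under extra structure: a common factor \citep{Koike21}, a covariance matrix with eigenvalues bounded away from zero \citep{CCK23}, or a log-concave distribution \citep{FK21,FK24}. We know of no result that reaches it without such structure.

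We settle the question. For bounded observations with arbitrary covariance, the approximation holds uniformly if and only if $(\log p)^3=o(n)$. For sub-exponential observations the exponent is still $3$, but a further factor $(\log n)^2$ is needed and cannot be removed. Behind both results is a comparison showing that the two maxima, after a little smoothing, differ only by a shift of order $n^{-1/2}\log p$.

The approach has a parallel in post-selection inference. \citet{HLM24}, building on \citet{LvdL16} and \citet{HLM23}, estimate the largest of many mediation effects. Their first $j$ observations choose a coordinate, and observation $j+1$ supplies a one-step correction for that choice. Because the choice is predictable, the corrections form a martingale whose variance can be stabilized however large $p$ is. Our argument also makes a predictable choice, for the maximum itself. The first $j$ observations choose a probability vector on the coordinates, and each coordinate carries an offset proportional to the logarithm of its weight. Observation $j+1$ then updates the weights by one step. The gain from the update is proportional to the Fisher information that the observation carries about the winning coordinate. The same information turns out to bound the non-Gaussian part of the observation's effect. The two terms cancel, and the cost of selection is paid only once, through the size of the offsets.

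Several other ingredients are classical. Replacing one summand at a time is Lindeberg's method, and its use with a smooth maximum follows \citet{Tal02}, \citet{Cha05} and \citet{CCK13}. Logarithmic offsets and potential functions are familiar from sequential prediction \citep{CBL06}. The sign of a Hessian comes from the theorem of \citet{Pre73}. For the bootstrap we use two independent replicates, following \citet{Hoe52}.

Section \ref{sec:target} defines the quantity to be bounded. Sections \ref{sec:influence} and \ref{sec:onestep} study the effect of one observation and the update of the weights, and Section \ref{sec:main} gives the main results. Section \ref{sec:competing} compares them with earlier bounds. Sections \ref{sec:subexp} and \ref{sec:sharp} treat unbounded observations and sharpness, and Section \ref{sec:boot} gives the application to the bootstrap. All proofs are in the Appendix.

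\section{The target quantity}\label{sec:target}

\subsection{Preliminaries}

Let $X_1,\ldots,X_n$, $n\ge2$, be random vectors in $\R^p$ adapted to a filtration $(\mathcal F_j)$, and put $S=n^{-1/2}\sum_jX_j$. We use the following conditions.
\begin{enumerate}[label={\bf (A.\arabic*)},leftmargin=3.5em]
\item $E[X_j\,|\,\mathcal F_{j-1}]=0$, and $\Sigma_j=E[X_jX_j^\top\,|\,\mathcal F_{j-1}]$ is nonrandom.
\item $|X_{jk}|\le B$ almost surely, for all $j$ and $k$.
\item The matrix $\Sigma=n^{-1}\sum_j\Sigma_j$ has unit diagonal.
\end{enumerate}
Independent centered vectors with finite variances satisfy (A.1). Condition (A.3) only fixes the scale, and $\Sigma$ may be singular. Let $Z\sim\mathcal N(0,\Sigma)$. The target is
\[
\rho=\sup_A\big|P(S\in A)-P(Z\in A)\big|,
\]
where $A$ ranges over all products of $p$ intervals.

Write $M(x)=\max_kx_k$, $\|x\|=\max_k|x_k|$, $\sigma^2=\max_k\Sigma_{kk}$ and $L=\log(ep)$. The vector of ones is $\one$, and $\partial_v$ is the derivative in direction $v$. The letter $C$ denotes absolute constants.

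We use two published results. Nazarov's inequality \citep{CCK17b} states that, under (A.3), for all $x\in\R^p$, $t\in\R$ and $h>0$,
\begin{equation}\label{eq:nazarov}
P\{t<M(x+Z)\le t+h\}\le Dh,\qquad D=\sqrt{2\log p}+2 .
\end{equation}
Pr\'ekopa's theorem states that integrating a jointly log-concave function over some of its variables gives a log-concave function of the others.

\subsection{The smoothed maximum}

Set
\begin{equation}\label{eq:tuning}
b=B/\sqrt n,\qquad \kappa=20b,\qquad \beta=1/(2000b),
\end{equation}
so that $\kappa\beta=1/100$, and fix $0<\lambda\le\beta$. Define
\[
F(y)=\beta^{-1}\log\sum_ke^{\beta y_k},\qquad \pi=\nabla F,\qquad f(t)=\frac1{1+e^{-\lambda t}},\qquad \chi=f'.
\]
The function $F$ is convex, $M\le F\le M+\beta^{-1}\log p$, and $\pi(y)$ is a probability vector. Direct calculation gives
\begin{equation}\label{eq:chi}
|\chi'|\le\lambda\chi,\qquad |\chi''|\le\lambda^2\chi,\qquad -\lambda^2/2\le(\log\chi)''\le0 .
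\end{equation}
If $U$ has the logistic density $\chi$ and is independent of $T$, then $Ef(T-t)=P(T+U>t)$.

\section{Influence of one observation on the maximum}\label{sec:influence}

Let $\Lambda$ be a positive semidefinite matrix, representing the covariance of the observations still to come, and let $Z_\Lambda\sim\mathcal N(0,\Lambda)$. Put
\[
u(y)=u_\Lambda(y)=Ef\{F(y+Z_\Lambda)\},\qquad G_k(y)=\frac{\partial u}{\partial y_k}(y)=E\psi_k(y+Z_\Lambda),
\]
where $\psi_k=\chi(F)\pi_k$, and let $g=\sum_kG_k$. One may read $G_k/g$ as the chance that coordinate $k$ wins, given that the maximum ends near zero. Define
\[
m_k[h]=\partial_h\log G_k,\qquad Q_k[v,h]=-\partial_v\partial_h\log G_k,\qquad |h|_y^2=\sum_kG_k(y)h_k^2,
\]
and
\begin{equation}\label{eq:IJ}
I_y(h)=\sum_kG_k\,m_k[h]^2,\qquad J_y(h)=I_y(h)+\lambda^2|h|_y^2 .
\end{equation}
Thus $I_y(h)$ is an unnormalized Fisher information about the winner, for a displacement $h$.

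Each $G_k$ is log-concave, so $\partial_h^2G_k\le G_km_k[h]^2$. The sum of these second derivatives is $\partial_h^2g$, which is easy to bound from below. A one-sided bound on each term and a bound on their sum control the sum of absolute values. This gives (Lemma \ref{lem:deriv})
\[
\big|\nabla^3u(y)[v,h,h]\big|\le4\|v\|\,J_y(h).
\]
The constant does not involve $p$, $\Lambda$ or the smoothing parameter $\beta$.

\section{One-step update of the selection weights}\label{sec:onestep}

Fix a sign $\epsilon\in\{1,-1\}$. The two signs will give the upper and lower bounds. Define
\begin{equation}\label{eq:V}
V_\Lambda(x)=\epsilon\,\min_\mu\ \epsilon\,u_\Lambda(x-\epsilon\kappa\log\mu),
\end{equation}
where $\mu$ ranges over probability vectors with positive entries and the logarithm acts coordinatewise. At the optimal $\mu$ we call $y=x-\epsilon\kappa\log\mu$ the \emph{optimal point}. It satisfies $\mu_k=G_k(y)/g(y)$ (Lemma \ref{lem:opt}). When $x$ is determined by the earlier observations, these weights are predictable.

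When an increment $\xi$ arrives, we replace $\mu$ by the one-step update
\begin{equation}\label{eq:update}
\mu_k'=\mu_k(1+\zeta_k),\qquad \zeta_k=m_k[\xi]-\sum_l\mu_lm_l[\xi].
\end{equation}
The vector $\zeta$ is the score of the selection weights in direction $\xi$. The update gains about $\kappa|\zeta|_y^2/2$, while the third-order error is at most a multiple of $bJ_y(\xi)$. Our choice of $\kappa$ makes the gain exceed the error, apart from a term in $\lambda^2$ (Lemma \ref{lem:step}).

\section{Stabilized comparison}\label{sec:main}

The remaining term in $\lambda^2$ is removed by a deterministic offset proportional to the variance still to come. Let
\begin{equation}\label{eq:W}
W(\Lambda,x)=V_\Lambda\big(x+\epsilon\kappa\lambda^2\operatorname{diag}\Lambda\big),\qquad \Lambda_j=\frac1n\sum_{i>j}\Sigma_i,\qquad S_j=\frac1{\sqrt n}\sum_{i\le j}X_i .
\end{equation}
We show that $\epsilon W(\Lambda_j,x+S_j)$ is a supermartingale. Comparing its first and last terms gives the following result.

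\begin{theorem}\label{thm:compare}
Assume (A.1)--(A.2). Let $0<\lambda\le\sqrt n/(2000B)$ and
\[
r=\frac B{\sqrt n}\big(2020\log p+20\lambda^2\sigma^2\big).
\]
Then, for every $x\in\R^p$,
\[
Ef\{M(x+Z)-r\}\le Ef\{M(x+S)\}\le Ef\{M(x+Z)+r\}.
\]
\end{theorem}

Under (A.3), the maximum $M(x+Z)$ has a density of order at most $\sqrt L$. A shift of order $BL/\sqrt n$ is therefore negligible when $B^2L^3=o(n)$. The next theorem makes this precise. Here $d_W$ is the Wasserstein distance of order one.

\begin{theorem}\label{thm:main}
Assume (A.1)--(A.2), and let $x\in\R^p$.
\begin{enumerate}[label=(\alph*)]
\item $\big|EM(x+S)-EM(x+Z)\big|\le2020\,B\log p/\sqrt n$.
\item If (A.3) holds, then
\[
\rho\le C\left(\frac{B^2L^3}n\right)^{1/6}.
\]
\item If $\Sigma_1=\cdots=\Sigma_n$, then
\[
d_W\{M(x+S),M(x+Z)\}\le\frac{CB\log(pn)\log n}{\sqrt n}.
\]
If (A.3) also holds, then $\rho\le C\{B^2L\log^2(pn)\log^2n/n\}^{1/4}$.
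\end{enumerate}
\end{theorem}

Part (b) proves the conjecture for bounded observations. Part (a) and the Wasserstein bound need no lower bound on the variances. As a special case of (a), the Rademacher and Gaussian averages of any finite set $T\subset[-a,a]^n$ differ by at most $2020\,a\log|T|$.

\section{Competing bounds}\label{sec:competing}

\noindent{\bf Unrestricted covariance.} For independent sub-exponential vectors, under a fourth-moment condition, \citet{CCKK22} bound $\rho$ by a multiple of $\{B^2\log^5(pn)/n\}^{1/4}$. Theorem \ref{thm:main}(b), and Theorem \ref{thm:subexp} below, enlarge the range of $\log p$ from $n^{1/5}$ to essentially $n^{1/3}$. For bounded i.i.d.\ data, Theorem \ref{thm:main}(c) is also at least as strong as their bound for every $p$, up to a constant. A preprint of \citet{GZ26}, which we cite from memory, reports the rate $n^{-1/3}\log^{7/3}(pn)$. That is faster than our bounds on $\rho$ when $p$ is polynomial in $n$, but it requires $\log^7(pn)=o(n)$.

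\medskip
\noindent{\bf Restricted covariance.} For bounded vectors, \citet{CCK23} obtain $BL^{3/2}n^{-1/2}\log n$, multiplied by a factor that diverges as the smallest eigenvalue of $\Sigma$ tends to zero. \citet{FKLZ23} obtain nearly root-$n$ rates when every three coordinates have a well-conditioned covariance matrix. These rates are faster than ours where they apply, but they exclude nearly collinear coordinates.

\section{Sub-exponential observations}\label{sec:subexp}

We now replace boundedness by the usual tail condition.
\begin{enumerate}[label={\bf (A.\arabic*)},leftmargin=3.5em,start=4]
\item The $X_j$ are independent, and $E\exp(|X_{jk}|/B)\le2$ for all $j$ and $k$.
\end{enumerate}

\begin{theorem}\label{thm:subexp}
Under (A.1), (A.3) and (A.4),
\[
\rho\le C\left(\frac{B^2L^3\log^2n}n\right)^{1/6}.
\]
\end{theorem}

It is enough to truncate each entry at a level of order $B\log n$, not $B\log p$. The discarded parts then move the maximum by only $O(B\log(pn)/\sqrt n)$.

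\section{Sharpness}\label{sec:sharp}

Let $p=p_n$ and $B=2$. Write $\rho_n^{\rm bd}$ for the supremum of $\rho$ over i.i.d.\ samples satisfying (A.1)--(A.3). Write $\rho_n^{\rm se}$ for the supremum over i.i.d.\ samples satisfying (A.1), (A.3) and (A.4).

\begin{theorem}\label{thm:sharp}
As $n\to\infty$,
\[
\rho_n^{\rm bd}\to0\iff(\log p)^3=o(n),\qquad\qquad \rho_n^{\rm se}\to0\iff(\log p)^3(\log n)^2=o(n).
\]
\end{theorem}

It is known that skewness obstructs the approximation at $\log p\asymp n^{1/3}$; see \citet{FK21}. The additional factor in the second condition comes from an example with singular covariance. In it, rare jumps of size $\log n$ contribute almost no variance but still move the maximum.

Theorem \ref{thm:main}(a) is also sharp. Let $N\le n$, and index the coordinates by $t\in\{-1,1\}^N$, so that $p=2^N$. Take $X_{jt}=BR_jt_j$ for $j\le N$, with independent random signs $R_j$, and take $X_j=0$ for $j>N$. Then
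\[
EM(S)-EM(Z)=\frac{1-\sqrt{2/\pi}}{\log2}\cdot\frac{B\log p}{\sqrt n}.
\]

\section{Application to the multiplier bootstrap}\label{sec:boot}

In practice $\Sigma$ is unknown. Let $e_1,\ldots,e_n$ be i.i.d.\ multipliers, independent of the data, with mean zero and variance one, and bounded by a fixed constant. Random signs are one choice. Put $S^*=n^{-1/2}\sum_je_j(X_j-\bar X)$.

\begin{theorem}\label{thm:boot}
Let the $X_j$ be i.i.d.\ and satisfy (A.1) and (A.3). Assume either (A.2) with $B^2L^3=o(n)$, or (A.4) with $B^2L^3\log^2n=o(n)$. Then, for any nonrandom vectors $x=x_n$,
\[
\sup_t\big|P\{M(x+S^*)\le t\,|\,X_1,\ldots,X_n\}-P\{M(x+S)\le t\}\big|\to0\quad\text{in probability}.
\]
\end{theorem}

Applied to $(X_j,-X_j)$, this justifies bootstrap critical values for $\|S\|$. It thus gives asymptotically exact simultaneous confidence intervals for $p$ means on a standardized scale, whatever their correlations.

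\section{Concluding remarks}

We have determined how fast the dimension may grow in the central limit theorem over rectangles when the covariance is unrestricted. The answer differs by a factor $(\log n)^2$ between bounded and sub-exponential data. We have not determined the optimal rate for $\rho$ itself: the exponents $1/6$ and $1/4$ in Theorem \ref{thm:main} are unlikely to be best possible. The martingale version needs nonrandom conditional covariances, and the bootstrap result covers only bounded multipliers. The numerical constants were chosen for convenience and are too large for finite-sample use.

\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{S.\arabic{equation}}

\section*{Proof of Theorem \ref{thm:compare}}

The proof uses Lemmas \ref{lem:deriv}--\ref{lem:step}, which are stated and proved at the end. Fix $j$ and $x$, and condition on $\mathcal F_{j-1}$. Let $\xi$ and $\xi'$ be independent, each with the conditional law of $X_j/\sqrt n$. They have mean zero, covariance $\Sigma_j/n$ and norm at most $b$. For $0\le s\le1$ put $\Lambda(s)=\Lambda_j+(1-s)\Sigma_j/n$ and
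\begin{equation}\label{eq:phi}
\varphi(s)=(1-s)\,W(\Lambda(s),x)+s\,EW(\Lambda(s),x+\xi).
\end{equation}
Then $\varphi(0)=W(\Lambda_{j-1},x)$ and $\varphi(1)=EW(\Lambda_j,x+\xi)$. We show that $\epsilon\varphi'\le0$.

Fix $s\in(0,1)$ and write $u=u_{\Lambda(s)}$. Let $y$ and $y_\xi$ be the optimal points for $W(\Lambda(s),x)$ and $W(\Lambda(s),x+\xi)$. Lemma \ref{lem:opt} gives $\|y_\xi-y\|\le2b$ and
\[
\frac{d}{ds}W(\Lambda(s),x)=-E\Big\{\tfrac12\nabla^2u(y)[\xi',\xi']+\epsilon\kappa\lambda^2|\xi'|_y^2\Big\}.
\]
The same formula holds at $x+\xi$, with $y_\xi$ in place of $y$ and the expectation over $\xi'$ only. These derivatives are bounded, so we may differentiate under the expectation in \eqref{eq:phi}. This gives $\epsilon\varphi'(s)={\rm(I)}+{\rm(II)}+{\rm(III)}$, where
\begin{align*}
{\rm(I)}&=\epsilon E\big\{W(\Lambda(s),x+\xi)-W(\Lambda(s),x)-\tfrac12\nabla^2u(y)[\xi,\xi]\big\},\\
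{\rm(II)}&=-\tfrac12\epsilon s\,E\big\{\nabla^2u(y_\xi)[\xi',\xi']-\nabla^2u(y)[\xi',\xi']\big\},\\
{\rm(III)}&=-\kappa\lambda^2E\big\{(1-s)|\xi'|_y^2+s|\xi'|_{y_\xi}^2\big\}.
\end{align*}
The point $y$ does not depend on $\xi$, so $E\langle G(y),\xi\rangle=0$. Lemma \ref{lem:step} therefore gives
\[
{\rm(I)}\le-7b\,EJ_y(\xi)+0.9\,\kappa\lambda^2E|\xi|_y^2 .
\]
Applying Lemma \ref{lem:deriv}(b) and (c) along the segment from $y$ to $y_\xi$ gives
\[
{\rm(II)}\le\tfrac12\cdot4\cdot2b\,e^{18\beta b}EJ_y(\xi')\le4.5\,b\,EJ_y(\xi).
\]
By Lemma \ref{lem:deriv}(a), $G_k(y_\xi)\ge e^{-6\beta b}G_k(y)\ge0.9\,G_k(y)$. Hence ${\rm(III)}\le-0.9\,\kappa\lambda^2E|\xi|_y^2$. Adding the three bounds shows that $\epsilon\varphi'(s)\le0$.

It follows that $\epsilon W(\Lambda_j,x+S_j)$ is a supermartingale, and in particular
\begin{equation}\label{eq:ends}
\epsilon\,EW(0,x+S)\le\epsilon\,W(\Sigma,x).
\end{equation}
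Take $\epsilon=1$. Since $-\log\mu\ge0$ and $F\ge M$, we have $W(0,z)\ge f\{M(z)\}$ for all $z$. Taking uniform weights in \eqref{eq:V} gives
\[
W(\Sigma,x)\le Ef\big\{M(x+Z)+(\beta^{-1}+\kappa)\log p+\kappa\lambda^2\sigma^2\big\}=Ef\{M(x+Z)+r\}.
\]
This proves the upper bound. For $\epsilon=-1$, the same reasoning gives
\[
W(0,z)\le f\{M(z)+\beta^{-1}\log p\},\qquad W(\Sigma,x)\ge Ef\{M(x+Z)-\kappa\log p-\kappa\lambda^2\sigma^2\}.
\]
The lower bound follows from \eqref{eq:ends} with $x$ replaced by $x-(\beta^{-1}\log p)\one$. \qed

\section*{Proof of Theorem \ref{thm:main}}

(a) The function $(4/\lambda)\{f(t)-1/2\}$ is bounded in absolute value by $|t|$, and it tends to $t$ as $\lambda\to0$. Let $\lambda\to0$ in Theorem \ref{thm:compare} and use dominated convergence.

\medskip
(b) Every product of intervals is an increasing limit of compact rectangles. A compact rectangle has the form $\{z:M(x+(z,-z))\le0\}$ for some $x\in\R^{2p}$. The vectors $(X_j,-X_j)$ satisfy (A.1)--(A.3). After doubling $p$, it therefore suffices to bound
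\[
\rho_x=\sup_t|H(t)|,\qquad H(t)=P\{M(x+S)\le t\}-P\{M(x+Z)\le t\}.
\]
Theorem \ref{thm: compare} and \eqref{eq:nazarov} give $|EH(t-U)|\le Dr$ for all $t$. Put $a=(\log7)/\lambda$, so that $P(|U|\le a)=3/4$. By monotonicity and \eqref{eq:nazarov}, $H\ge H(t_0)-2aD$ on $[t_0,t_0+2a]$ for any $t_0$. Thus
\[
Dr\ge EH(t_0+a-U)\ge\tfrac34\{H(t_0)-2aD\}-\tfrac14\rho_x .
\]
The same inequality holds with $-H(t_0)$ in place of $H(t_0)$, by using the interval $[t_0-2a,t_0]$. Hence $\rho_x\le2Dr+6D/\lambda$.

We may assume $bL^{3/2}\le2000^{-3/2}$, since otherwise the claim is trivial. Then $\lambda=b^{-1/3}$ is at most $\beta$, and this choice gives
\[
\rho_x\le C\big(bL^{3/2}+b^{1/3}L^{1/2}\big)\le C\big(bL^{3/2}\big)^{1/3}.
\]

(c) Take $\lambda=\beta$, and put $\bar I_y(h)=\int I_{y-t\one}(h)\,dt$. Because $\chi$ is a probability density, $\int g(y-t\one)\,dt=1$ for every $y$. Integrating identity \eqref{eq:identity} below over $t$ shows that the integral of $\sum_kG_kQ_k[h,h]$ equals $\bar I_y(h)$. Using this in place of \eqref{eq:Qbound} in the proof of Lemma \ref{lem:deriv}(b) and (c), we obtain
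\begin{equation}\label{eq:integrated}
\int\big|\nabla^3u(y-t\one)[v,h,h]\big|\,dt\le2\|v\|\bar I_y(h),\qquad \bar I_{y+v}(h)\le e^{9\beta\|v\|}\bar I_y(h).
\end{equation}
For step $j$ and a starting point $y$, define $\varphi_t$ as in \eqref{eq:phi}, with $u_{\Lambda(s)}(y-t\one)$ in place of $W(\Lambda(s),x)$. Writing $z=y-t\one$, we have
\begin{align*}
\varphi_t'(s)={}&E\big\{u(z+\xi)-u(z)-\langle G(z),\xi\rangle-\tfrac12\nabla^2u(z)[\xi,\xi]\big\}\\
&-\tfrac s2E\big\{\nabla^2u(z+\xi)[\xi',\xi']-\nabla^2u(z)[\xi',\xi']\big\}.
\end{align*}
By \eqref{eq:integrated} and Taylor's formula with integral remainder, $\int|\varphi_t'(s)|\,dt\le Cb\,E\bar I_y(\xi)$.

We next bound $E\bar I_y(\xi)$. If a probability measure has density at most $K$ with respect to the standard normal law, then its mean $w$ satisfies $w^\top w\le2\log K$. Indeed, Jensen's inequality gives $e^{w^\top w}\le Ke^{w^\top w/2}$. Apply this to the density $\psi_k(z+\Lambda(s)^{1/2}\,\cdot\,)/G_k(z)$. It is at most $\beta/G_k(z)$, and its mean is $\Lambda(s)^{1/2}\nabla\log G_k(z)$. Since $\Lambda(s)\succeq(n-j)\Sigma/n$ and $\xi$ has covariance $\Sigma/n$, for $j<n$ we get
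\[
E\bar I_y(\xi)\le\frac2{n-j}\int\sum_kG_k(y-t\one)\log\frac\beta{G_k(y-t\one)}\,dt .
\]
Now $(k,t)\mapsto G_k(y-t\one)$ is a probability density whose second marginal is the law of $F(y+Z_{\Lambda(s)})+U$. By the Gaussian Poincar\'e inequality, that law has variance at most $\sigma^2+4/\beta^2$. Normal laws maximize entropy for a given variance, and $\beta^2\sigma^2\le n$. The integral is therefore at most
\[
\log p+\tfrac12\log\{2\pi e(\beta^2\sigma^2+4)\}\le C\log(pn).
\]
For $j=n$, Lemma \ref{lem:deriv}(a) gives $\bar I_y(\xi)\le9\beta^2b^2\le1$. Summing over $j$, with $y=x+S_{j-1}$ at step $j$, gives
\[
\int\big|P\{F(x+S)+U>t\}-P\{F(x+Z)+U>t\}\big|\,dt\le Cb\log(pn)\log n .
\]
The left side is a Wasserstein distance. Replacing $F+U$ by $M$ changes it by at most $2(\beta^{-1}\log p+E|U|)\le CbL$. This proves the first claim. The second follows, after doubling $p$, from the standard inequality $\rho_x\le(2D\,d_W)^{1/2}$. \qed

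\section*{Proofs of Theorems \ref{thm:subexp}, \ref{thm:sharp} and \ref{thm:boot}}

\begin{proof}[Proof of Theorem \ref{thm:subexp}]
Put $\Delta=B^2L^3\log^2n/n$. Conditions (A.3) and (A.4) imply $B^2\ge1/2$, and we may assume that $\Delta$ is below a small absolute constant. Let $\tau=8B\log n$. Let $X''_{jk}$ be the centered version of $X_{jk}1(|X_{jk}|>\tau)$, and put $X_j'=X_j-X_j''$. Then $\|X'_j\|\le2\tau$. For integers $i\ge2$ we have $|t|^i\le i!(2B)^ie^{|t|/(2B)}$, and so
\[
E|X''_{jk}|^i\le2^i\,i!\,(2B)^i\cdot2e^{-\tau/(2B)}=\frac{i!}2\,v\,(4B)^{i-2},\qquad v=64B^2n^{-4}.
\]
Let $S'$ and $S''$ be the corresponding normalized sums. Let $(Z',Z'')$ be centered Gaussian with the covariance of $(S',S'')$, so that we may take $Z=Z'+Z''$. Bernstein's inequality \citep[Theorem 2.10]{BLM13}, the Gaussian tail bound and a union bound give
\[
P(\|S''\|>h)\le1/n,\qquad P(\|Z''\|>h)\le1/n,\qquad h=CB\log(2pn)/\sqrt n .
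\]
Each coordinate of $S'$ has standard deviation at least $1-\sqrt v\ge1/2$. After rescaling the coordinates, Theorem \ref{thm:main}(b) shows that the rectangle distance between $S'$ and $Z'$ is at most $C\Delta^{1/6}$. Therefore
\[
P\{M(x+S)\le0\}\le P\{M(x+Z)\le2h\}+C\Delta^{1/6}+2/n,
\]
and the analogous lower bound holds with $-2h$. Since $Dh\le C\Delta^{1/2}$, the result follows from \eqref{eq:nazarov} after doubling $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Sufficiency follows from Theorems \ref{thm:main}(b) and \ref{thm:subexp}. For necessity, let $w_n=1$ in the bounded case and $w_n=\log n$ in the sub-exponential case. Suppose that $w_n^2(\log p)^3\ge c^3n$ along a subsequence, for some $c>0$, and work along that subsequence. Put
\[
\ell=\frac c3\Big(\frac n{w_n^2}\Big)^{1/3},\qquad N=\lceil e^\ell\rceil,\qquad q=\ell/n .
\]
Let $a=1$ in the bounded case and $a=\log(1/q)$ in the sub-exponential case. In both cases $a\ell^{3/2}/\sqrt n\to\gamma$ for some $\gamma\in(0,\infty)$. Also $N^2\le p$ for large $n$, so by repeating coordinates we may work in dimension $N^2$.

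Take independent random signs $R_1,\ldots,R_N$ and independent Bernoulli$(q)$ variables $Y_1,\ldots,Y_N$. Let one observation have coordinates
\[
R_k+a(Y_l-q),\qquad 1\le k,l\le N .
\]
In the bounded case these are at most $2$ in absolute value. In the other case the expectation in (A.4), with $B=2$, is at most $e^{1/2}e^{aq/2}(1+q^{1/2})$, which is below $2$ for large $n$. All coordinates have the same variance, which is at least one. Standardizing them preserves these bounds and does not change $\rho$.

The maximum splits into independent parts as $M(S)=M(S^R)+M(S^Y)$, and likewise $M(Z)=M(Z^R)+M(Z^Y)$. For $K\sim{\rm Binomial}(n,q)$ and fixed $t>1$, Chernoff's bound and Stirling's formula give
\[
\ell^{-1}\log P(K\ge t\ell)\to-(t\log t-t+1).
\]
The limit equals $-1$ at $t=e$. Hence the largest of $N$ independent copies of $K$ is $(e+o_p(1))\ell$. The largest of $N$ independent standard normals is $(1+o_p(1))\sqrt{2\ell}$. It follows that, in probability,
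\[
\sqrt{2\ell}\,M(S^Y)\to\sqrt2\,(e-1)\gamma,\qquad \sqrt{2\ell}\,M(Z^Y)\to2\gamma .
\]
For suitable constants $c_N$, the variable $\sqrt{2\ell}\,\{M(Z^R)-c_N\}$ has a Gumbel limit.

Suppose now that the supremum of $\rho$ tends to zero. The signs alone form an admissible sample, so $\sqrt{2\ell}\,\{M(S^R)-c_N\}$ has the same Gumbel limit. Then $\sqrt{2\ell}\,\{M(S)-c_N\}$ and $\sqrt{2\ell}\,\{M(Z)-c_N\}$ converge to two different translates of that law, because $\sqrt2(e-1)\ne2$. The sets $\{M\le t\}$ are rectangles, so this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boot}]
Put $S^\circ=n^{-1/2}\sum_je_jX_j$, and define
\[
\hat\Psi(t)=P\{M(x+S^\circ)\le t\,|\,X_1,\ldots,X_n\},\qquad \Psi(t)=P\{M(x+Z)\le t\}.
\]
Let $(e_j')$ be an independent copy of the multipliers. The vectors $(e_jX_j,e_j'X_j)\in\R^{2p}$ have a block diagonal covariance matrix with both blocks equal to $\Sigma$. They satisfy the assumed tail condition with $B$ multiplied by a constant. Their rectangle distance $\tilde\rho$ therefore tends to zero, by Theorem \ref{thm:main}(b) or Theorem \ref{thm:subexp}.

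Both $E\hat\Psi(t)$ and $E\hat\Psi(t)^2$ are rectangle probabilities for the normalized sum of these vectors. They are within $\tilde\rho$ of $\Psi(t)$ and $\Psi(t)^2$, respectively. Hence $E\{\hat\Psi(t)-\Psi(t)\}^2\le3\tilde\rho$. Using the quantiles of orders $1/K,\ldots,(K-1)/K$ of the continuous function $\Psi$, we get
\[
E\sup_t|\hat\Psi(t)-\Psi(t)|\le1/K+(3K\tilde\rho)^{1/2}.
\]
The right side tends to zero if $K\to\infty$ slowly enough.

Since $\rho\to0$, we have $\|S\|=O_p(\sqrt L)$. Thus $\|S^*-S^\circ\|=|\bar e|\,\|S\|=O_p(\sqrt{L/n})=o_p(n^{-1/4})$. Because $Dn^{-1/4}\to0$, inequality \eqref{eq:nazarov} allows us to replace $S^\circ$ by $S^*$. Finally, $\Psi$ is within $\rho$ of the distribution function of $M(x+S)$.
\end{proof}

\subsection*{Proofs of lemmas}

The constants in \eqref{eq:tuning} are in force, and $\Lambda$ is any positive semidefinite matrix.

\begin{lemma}\label{lem:deriv}
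For all $y,v,h\in\R^p$:
\begin{enumerate}[label=(\alph*)]
\item $|m_k[v]|\le3\beta\|v\|$, \ $0\le Q_k[v,v]\le3\beta^2\|v\|^2$, \ and \ $I_y(v)\le10\beta^2|v|_y^2$;
\item $|\nabla^3u(y)[v,h,h]|\le4\|v\|J_y(h)$;
\item $J_{y+v}(h)\le e^{9\beta\|v\|}J_y(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inside expectations, functions are evaluated at $y+Z_\Lambda$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
E\big[\chi(F)\langle\pi,h\rangle^2\big]\le|h|_y^2 .
\end{equation}

(a) We have $\log\psi_k(z)=\beta z_k+\omega\{F(z)\}$, where $\omega(t)=\log\chi(t)-\beta t$. By \eqref{eq:chi} and $\lambda\le\beta$, we have $-2\beta\le\omega'\le0$ and $-\beta^2/2\le\omega''\le0$. Also $0\le\partial_v^2F\le\beta\|v\|^2$. Thus
\begin{align*}
\partial_v\log\psi_k&=\beta v_k+\omega'(F)\langle\pi,v\rangle,\\
-\partial_v^2\log\psi_k&=-\omega''(F)\langle\pi,v\rangle^2-\omega'(F)\,\partial_v^2F\in[0,3\beta^2\|v\|^2].
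\end{align*}
So $\psi_k$ is log-concave. Pr\'ekopa's theorem, applied to $\psi_k(y+\Lambda^{1/2}z)e^{-z^\top z/2}$, shows that $G_k$ is log-concave. That is, $Q_k$ is positive semidefinite.

Now tilt the law of $Z_\Lambda$ by $\psi_k/G_k$. Under the tilted law, $m_k[v]$ is the mean of $\partial_v\log\psi_k$, and $Q_k[v,v]$ is the mean of $-\partial_v^2\log\psi_k$ minus the variance of $\partial_v\log\psi_k$. This gives the first two claims. For the third,
\[
G_km_k[v]^2\le E\big[\psi_k\{2\beta^2v_k^2+8\beta^2\langle\pi,v\rangle^2\}\big].
\]
Sum over $k$ and use \eqref{eq:jensen}.

(b) Since $\partial_h^2G_k=G_k(m_k[h]^2-Q_k[h,h])$, we have
\begin{equation}\label{eq:identity}
\sum_kG_kQ_k[h,h]=I_y(h)-\partial_h^2g .
\end{equation}
From $g=E\chi(F)$, together with \eqref{eq:chi}, \eqref{eq:jensen} and $\partial_h^2F\ge0$,
\[
-\partial_h^2g=-E\big[\chi''(F)\langle\pi,h\rangle^2+\chi'(F)\,\partial_h^2F\big]\le\lambda^2|h|_y^2+\lambda E\big[\chi(F)\,\partial_h^2F\big].
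\]
Computing $\partial_h^2u$ in two ways gives
\[
E\big[\chi(F)\,\partial_h^2F\big]=\sum_kG_km_k[h]h_k-E\big[\chi'(F)\langle\pi,h\rangle^2\big]\le I_y(h)^{1/2}|h|_y+\lambda|h|_y^2 .
\]
Hence $-\partial_h^2g\le\frac12I_y(h)+\frac52\lambda^2|h|_y^2$, and \eqref{eq:identity} yields
\begin{equation}\label{eq:Qbound}
\sum_kG_kQ_k[h,h]\le3J_y(h).
\end{equation}
Finally $\nabla^3u[v,h,h]=\sum_kv_kG_k(m_k[h]^2-Q_k[h,h])$, which proves (b).

(c) Differentiating \eqref{eq:IJ} in $y$ gives
\[
\partial_vJ_y(h)=\sum_kG_km_k[v]\big(m_k[h]^2+\lambda^2h_k^2\big)-2\sum_kG_km_k[h]\,Q_k[v,h].
\]
The first sum is at most $3\beta\|v\|J_y(h)$ in absolute value. Since $Q_k$ is positive semidefinite, $Q_k[v,h]^2\le3\beta^2\|v\|^2Q_k[h,h]$. By the Cauchy--Schwarz inequality and \eqref{eq:Qbound}, the second term is at most $6\beta\|v\|J_y(h)$ in absolute value. Gr\"onwall's inequality completes the proof.
\end{proof}

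\begin{lemma}\label{lem:opt}
The optimum in \eqref{eq:V} is attained at a unique $\mu$. The optimal point $y=y(x)$ satisfies $\mu_k=G_k(y)/g(y)$ and $\|y(x')-y(x)\|\le2\|x'-x\|$. Moreover, let $\Lambda(s)=\Lambda+(1-s)\Gamma$ with $\Gamma\succeq0$, and let $x(s)$ be affine. Then $V_{\Lambda(s)}(x(s))$ is continuous on $[0,1]$, and on $(0,1)$ its derivative is
\[
-\tfrac12\operatorname{tr}\{\Gamma\,\nabla^2u_{\Lambda(s)}(y)\}+\langle G(y),x'(s)\rangle .
\]
\end{lemma}

\begin{proof}
For $\epsilon=1$ we minimize a function that is less than one in the interior of the simplex and tends to one at its boundary. The minimum is therefore attained. For $\epsilon=-1$ we maximize
\[
Ef\Big\{\beta^{-1}\log\sum_k\mu_k^{1/100}e^{\beta(x_k+Z_{\Lambda,k})}\Big\},
\]
which is continuous on the closed simplex. If $\mu_k=0$, move a proportion $\delta$ of the mass to coordinate $k$. Shrinking the other weights loses $O(\delta)$. By Fatou's lemma, the new term gains at least a positive multiple of $\delta^{1/100}$ for small $\delta$. So every maximizer is interior.

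At an interior optimum, $G_k(y)/\mu_k$ does not depend on $k$. Hence $\mu_k=G_k(y)/g(y)$, and
\begin{equation}\label{eq:fixed}
y=x-\epsilon\kappa\log\{G(y)/g(y)\}.
\end{equation}
By Lemma \ref{lem:deriv}(a), the right side is Lipschitz in $y$ for the norm $\|\cdot\|$, with constant $6\kappa\beta=0.06$. This gives uniqueness and the Lipschitz bound in $x$.

The implicit function theorem, applied to \eqref{eq:fixed}, shows that $\mu$ is differentiable in $s\in(0,1)$. Its variation does not contribute to the derivative of $V$, because $\sum_kG_k\dot\mu_k/\mu_k=g\sum_k\dot\mu_k=0$. The stated formula is then the heat equation for $u$. Continuity on $[0,1]$ holds because $f\circ F$ is Lipschitz.
\end{proof}

\begin{lemma}\label{lem:step}
Let $y$ be the optimal point for $V_\Lambda(x)$, and let $\|\xi\|\le b$. Then
\[
\epsilon\Big\{V_\Lambda(x+\xi)-V_\Lambda(x)-\langle G(y),\xi\rangle-\tfrac12\nabla^2u(y)[\xi,\xi]\Big\}\le-7b\,J_y(\xi)+0.9\,\kappa\lambda^2|\xi|_y^2 .
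\]
\end{lemma}

\begin{proof}
All derivatives are taken at $y$, and we drop the subscript $y$. Let $\zeta$ and $\mu'$ be as in \eqref{eq:update}, and put $\bar m=\sum_k\mu_km_k[\xi]$. By Lemmas \ref{lem:deriv}(a) and \ref{lem:opt},
\[
|\bar m|\le0.0015,\qquad \|\zeta\|\le0.003,\qquad \sum_kG_k\zeta_k=0 .
\]
So $\mu'$ is a probability vector with positive entries. Put $\eta_k=\log(1+\zeta_k)$ and $v=\xi-\epsilon\kappa\eta$. Using $\mu'$ as a candidate in \eqref{eq:V} gives $\epsilon V_\Lambda(x+\xi)\le\epsilon u(y+v)$. By Taylor's formula, the left side of the lemma is at most
\begin{equation}\label{eq:taylor}
-\kappa\sum_kG_k\eta_k-\kappa\nabla^2u[\xi,\eta]+\frac{\kappa^2}2\big|\nabla^2u[\eta,\eta]\big|+|R|,
\end{equation}
where $R$ is the third-order remainder for the step $v$.

In the present range of $\zeta_k$ we have $0\le\zeta_k-\eta_k\le0.51\zeta_k^2$, $\zeta_k\eta_k\ge0.99\zeta_k^2$ and $|\eta_k|\le1.01|\zeta_k|$. Also $\nabla^2u[h,\eta]=\sum_kG_km_k[h]\eta_k$ for every $h$. Therefore
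\begin{align*}
0\le-\sum_kG_k\eta_k&=\sum_kG_k(\zeta_k-\eta_k)\le0.51\,|\zeta|^2,\\
\nabla^2u[\xi,\eta]&=\sum_kG_k\zeta_k\eta_k+\bar m\sum_kG_k\eta_k\ge0.98\,|\zeta|^2,\\
\frac\kappa2\big|\nabla^2u[\eta,\eta]\big|&\le\frac\kappa2\,I(\eta)^{1/2}|\eta|\le\frac{\sqrt{10}}2\,\kappa\beta\,|\eta|^2\le0.02\,|\zeta|^2 .
\end{align*}
The first three terms of \eqref{eq:taylor} thus sum to at most $-0.45\,\kappa|\zeta|^2$.

Next, $|\zeta|^2=I(\xi)-g\bar m^2$ and $g\bar m=\partial_\xi g=E[\chi'(F)\langle\pi,\xi\rangle]$. The Cauchy--Schwarz inequality, \eqref{eq:chi} and \eqref{eq:jensen} give $g\bar m^2\le\lambda^2|\xi|^2$. Hence
\begin{equation}\label{eq:zeta}
J(\xi)-2\lambda^2|\xi|^2\le|\zeta|^2\le J(\xi).
\end{equation}
For the remainder, note that $\|v\|\le2b$ and that $J^{1/2}$ is a seminorm. Lemma \ref{lem:deriv}(a) and \eqref{eq:zeta} give
\[
J(v)^{1/2}\le J(\xi)^{1/2}+\sqrt{11}\,\kappa\beta\,|\eta|\le1.04\,J(\xi)^{1/2}.
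\]
By Lemma \ref{lem:deriv}(b) and (c),
\[
|R|\le\tfrac16\cdot4\cdot2b\,e^{18\beta b}J(v)\le2b\,J(\xi).
\]
So \eqref{eq:taylor} is at most $-0.45\,\kappa\{J(\xi)-2\lambda^2|\xi|^2\}+2bJ(\xi)$. Since $\kappa=20b$, this is the stated bound.
\end{proof}

\end{document}
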